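\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}
\usepackage{lmodern}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\St}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jk}{\langle k\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[On long waves near Couette flow]{On long waves near Couette flow and the hydrostatic limit in Sobolev regularity}
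\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Navier-Stokes equations near Couette flow in a channel with no-slip walls, for perturbations whose horizontal length scale is comparable to the Reynolds number. Our first result is that Couette flow is asymptotically stable with respect to such long waves, under a Sobolev smallness condition which is independent of the viscosity. In this regime only vertical dissipation survives and the equations lose a derivative. We recover it by mixing, without analyticity, Gevrey regularity or convexity.

As a second result we construct global Sobolev solutions of the hydrostatic Navier-Stokes equations near Couette flow and justify the hydrostatic approximation for all times, with an error of order $\nu^2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}
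A viscous incompressible fluid between a wall at rest and a wall sliding at unit speed is governed by the Navier-Stokes equations
\begin{align}
\label{eq:NS}
\begin{split}
\p_\tau V+V\cdot\nabla V+\nabla p&=\nu\Delta V,\qquad \nabla\cdot V=0,\\
V|_{y=0}&=0,\qquad V|_{y=1}=e_1.
\end{split}
\end{align}
The domain is the channel $\R\times(0,1)\ni(X,y)$, and $\nu\in(0,1]$ is the inverse Reynolds number. For every $\nu$ the Couette flow $(y,0)$ is a stationary solution.

We are interested in perturbations which vary on the length scale $\nu^{-1}$, and call these \emph{long waves}. Thus we set
\begin{align*}
t=\nu\tau,\qquad x=\nu X,\qquad V=\big(y+u(t,x,y),\ \nu v(t,x,y)\big),
\end{align*}
which turns \eqref{eq:NS} into
\begin{align}
\label{eq:scaled}
\begin{split}
\dt u+(y+u)\p_xu+v(1+\p_yu)+\p_xp&=(\nu^2\p_x^2+\p_y^2)u,\\
\nu^2\big(\dt v+(y+u)\p_xv+v\p_yv\big)+\p_yp&=\nu^2(\nu^2\p_x^2+\p_y^2)v,\\
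\p_xu+\p_yv=0,\qquad (u,v)|_{y=0,1}&=0.
\end{split}
\end{align}
The same system describes a flow in a thin gap of aspect ratio $\nu$. For $\nu=0$ it is known as the \emph{hydrostatic Navier-Stokes} system. Two questions meet in \eqref{eq:scaled}.

The first is how large a perturbation of Couette flow may be. Linear stability at all Reynolds numbers is a theorem of Romanov \cite{Rom}. On $\T\times\R$ nonlinear stability holds for Sobolev perturbations of size $\nu^{1/2}$ \cite{BVW} and in fact $\nu^{1/3}$ \cite{MZ}. With no-slip walls the size $\nu^{1/2}$ was reached by Chen, Li, Wei and Zhang \cite{CLWZ} in the periodic channel and by Chen, Li and Miao \cite{CLM} in the infinite channel; see \cite{LSZ} for monotone shear flows. Conditions which do not degenerate as $\nu\to0$ are known for Gevrey data, either without walls \cite{BMV} or with Navier boundary conditions \cite{BHIW}.

The second question is whether the limit $\nu\to0$ in \eqref{eq:scaled} can be justified in finite regularity. Since $v=-\int_0^y\p_xu$, the limit system loses a horizontal derivative, while its dissipation is only vertical. Renardy \cite{Ren} showed that this loss can cause ill-posedness. In the inviscid case it is cancelled if the velocity profile is convex \cite{Bre,Gre,MW}. For the viscous problem with walls at rest the following is known:
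\begin{itemize}
\item For small \emph{analytic} data, Paicu, Zhang and Zhang \cite{PZZ} proved global existence and convergence.
\item For \emph{convex Gevrey} data, G\'erard-Varet, Masmoudi and Vicol \cite{GMV} proved local well-posedness. The local-in-time limit and the improvement of the Gevrey index from $9/8$ to $3/2$ are due to \cite{WWZ,GIM,WW}.
\end{itemize}
The possibility of a Sobolev theory is raised as an open question in \cite{GMV} and again in \cite{LXY}.

Our starting point is an idea which Zillinger \cite{Zil} developed for another problem. In the Boussinesq equations on $\T\times\R$, the coupling through a temperature profile $T(y)$ is usually handled by a cancellation which requires $T'>0$. He showed that near Couette flow this sign condition can be traded for smallness, even if the dissipation is only vertical. A Fourier mode feels the coupling near its resonant time, with a strength whose time integral is controlled, and outside a window of length $\nu^{-1/3}$ the dissipation takes over. In \eqref{eq:scaled} the part of $T'$ is played by $\p_y^2u$, the sign condition is convexity, and a mode of horizontal frequency $k$ sees the effective viscosity $1/|k|$. We show that here the trade can be made uniformly in $k$ and $\nu$.

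We call $(u_{in},v_{in})$ \emph{admissible} if it is divergence-free and vanishes on both walls. The following theorem is our stability result.

\begin{thm}
\label{thm:main}
There exist constants $\delta,\gamma,C>0$ with the following property. Let $0<\nu\le1$ and let $(u_{in},v_{in})$ be admissible with
\begin{align*}
\|(u_{in},v_{in})\|_{H^6(\R\times(0,1))}\le\delta.
\end{align*}
Then the unique strong solution $(u^\nu,v^\nu)$ of \eqref{eq:scaled} satisfies
\begin{align}
\label{eq:decay}
\|(u^\nu,v^\nu)(t)\|_{H^2\cap W^{1,\infty}}\le Ce^{-\gamma t}\|(u_{in},v_{in})\|_{H^6}\qquad\text{for all }t\ge0.
\end{align}
In particular, the solution of \eqref{eq:NS} with initial data $(y+u_{in}(\nu X,y),\nu v_{in}(\nu X,y))$ satisfies $\|V(\tau)-(y,0)\|_{W^{1,\infty}}\le C\delta e^{-\gamma\nu\tau}$.
\end{thm}

The estimates behind this theorem include the case $\nu=0$, and they yield the hydrostatic limit.

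\begin{thm}
\label{thm:limit}
The constants in Theorem \ref{thm:main} can be chosen such that, for the same data, the hydrostatic Navier-Stokes system has a global strong solution $(u^0,v^0)$ which satisfies \eqref{eq:decay}. If moreover $\|(u_{in},v_{in})\|_{H^{11}}\le\delta$, then for all $0<\nu\le1$ and $t\ge0$
\begin{align*}
\|(u^\nu,v^\nu)(t)-(u^0,v^0)(t)\|_{L^2\cap L^\infty}\le C\nu^2e^{-\gamma t}\|(u_{in},v_{in})\|_{H^{11}}.
\end{align*}
\end{thm}

Here a strong solution is one in $L^2_tH^2\cap H^1_tL^2$.

\begin{itemize}
\item The amplitude $\delta$ does not depend on the Reynolds number. In the original variables the perturbation may have $L^2$ norm of order $\nu^{-1/2}$, far outside the range of \cite{CLWZ,CLM}. For wavelengths of order one our condition is more restrictive than theirs.
\item To our knowledge, Theorem \ref{thm:limit} is the first global existence result, and the first global-in-time hydrostatic limit, for Sobolev data with no-slip walls and only vertical viscosity in the limit.
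\item The profiles $y+u_{in}(x,\cdot)$ may have any number of inflection points. No compatibility condition is imposed beyond admissibility.
\item The relative motion of the walls is essential, and we make no claim about walls at rest. For $\nu=0$ we prove uniqueness only in the ball in which the solution is constructed. The exponents $6$ and $11$ have not been optimized.
\item Two obstacles are absent from \cite{Zil}. The first is the transport term $u\p_x$, which is too strong to be absorbed by enhanced dissipation. We remove it by Crocco's change of variables, a classical tool for the Prandtl equations \cite{OS}. It turns out to preserve incompressibility and to linearize the convective terms of the full system \eqref{eq:scaled}.
\item The second obstacle is the vorticity created at the walls. Here we use Romanov's Airy function argument \cite{Rom}. As in \cite{CLWZ,BH,CLM} we split off boundary correctors, and as in \cite{CLWZ} we use weights which are small near the walls. The new point is an estimate which returns the pressure gradient in exactly the norm of the force.
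\end{itemize}

We proceed in the following order:
\begin{itemize}
\item Section \ref{sec:model} discusses two model problems, one in which a derivative is lost and one in which it is gained. They lead to three questions Q1--Q3.
\item Section \ref{sec:linear} treats the linearized problem, first for frequencies where dissipation dominates, then where the shear dominates, and finally with initial data.
\item Section \ref{sec:nonlinear} rewrites the nonlinear problem as a perturbation of the linear one and proves Theorems \ref{thm:main} and \ref{thm:limit}.
\end{itemize}

\subsection{Notation}
\label{sec:notation}
From now on $0\le\nu\le1$. The nonlinear problem will be studied with the total horizontal velocity $z=y+u\in(0,1)$ as vertical coordinate, so we use the letter $z$ in the linear problem as well. We write
\begin{align*}
u=\p_z\phi,\qquad v=-\p_x\phi,\qquad w=(u,\nu v),\qquad \phi=\p_z\phi=0\text{ for }z=0,1,
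\end{align*}
and use the scaled operators
\begin{gather*}
\nabla=(\nu\p_x,\p_z),\qquad\nabla^\perp=(\p_z,-\nu\p_x),\qquad\Delta=\nu^2\p_x^2+\p_z^2,\\
\curl F=\p_zF_1-\nu\p_xF_2,\qquad\dive F=\nu\p_xF_1+\p_zF_2.
\end{gather*}
Thus $w=\nabla^\perp\phi$ and $\omega:=\curl w=\Delta\phi$. The linearized problem with a force $F$ is
\begin{align}
\label{eq:lin}
(\dt+z\p_x)w+ve_1-\Delta w+G=F,\qquad\curl G=0,\qquad\phi|_{t=0}=\phi_{in}.
\end{align}
For $\nu>0$ the unknown $G$ is the pressure gradient $(\p_xp,\nu^{-1}\p_zp)$.

The Fourier transform in $x$ is denoted by $\tilde F(k)$. With $\jk=\max(1,|k|)$ we associate to each frequency $k\in\R$ the numbers and weights
\begin{gather*}
\alpha=\nu k,\qquad\mu=\langle\alpha\rangle,\qquad\kappa=\jk^{1/3},\\
\chi=\min(z,1-z),\qquad\beta=\min(1,\mu\chi),\qquad\rho=\beta+\min(1,\mu/\kappa).
\end{gather*}
For functions of $z$, a prime denotes $\p_z$, $\|\cdot\|$ is the norm of $L^2(0,1)$, and
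\begin{align*}
\|b\|_{(n)}=\sum_{j=0}^n\mu^{n-j}\|\p_z^jb\|,\qquad\|b\|_{W_k}=\mu\|b\|_{(1)}+\|\beta b''\|.
\end{align*}
We abbreviate $W=W_0$, so that $\|b\|_W=\|b\|+\|b'\|+\|\chi b''\|$. Forces are split into a rough and a smooth part:
\begin{align*}
\|F\|_{Z_k}=\inf\big\{\|\rho F^r\|+(\jk\mu)^{-1/2}\|F^s\|_{W_k}:\ F=F^r+F^s\big\}.
\end{align*}
All these norms are equivalent to Hilbert norms, with universal constants.

Constants implicit in $\lesssim$ and $\approx$ never depend on $\nu$, $k$ or the spectral parameter $\lambda$. We will often use the elementary inequalities
\begin{gather}
\label{eq:sup}
\|b\|_{L^\infty}\lesssim\mu^{-1/2}\|b\|_{(1)},\qquad\|F\|_{Z_k}\lesssim\|F\|\lesssim\jk^{1/2}\|F\|_{Z_k},\\
\label{eq:hardy}
\mu\|\zeta/\beta\|_{(1)}\lesssim\|\zeta\|_{(2)}\lesssim\|\zeta''-\alpha^2\zeta\|\qquad\text{for }\zeta\in H^2\cap H^1_0.
\end{gather}
The first part of \eqref{eq:hardy} follows from Hardy's inequalities $\|\zeta/z\|\lesssim\|\zeta'\|$ and $\|(\zeta/z)'\|\lesssim\|\zeta''\|$. In a symbol such as $L^2W$ or $H^{2/3}L^2$, the first space refers to $t\in(0,\infty)$.

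\section{Model Cases of Derivative Loss and Gain}
\label{sec:model}
Before turning to \eqref{eq:lin} we isolate the two competing mechanisms. Neither is new. The first is the instability found by Renardy \cite{Ren}, who also gave profiles to which the following lemma applies.

\begin{lem}
\label{lem:loss}
Let $U(y)$ be smooth and suppose that $\int_0^1(U-c)^{-2}dy=0$ for some $c$ with $\im c>0$. Then for every $k>0$ the linearized inviscid hydrostatic equations
\begin{align*}
\dt u+U\p_xu+vU'+\p_xp=0,\qquad\p_yp=0,\qquad\p_xu+\p_yv=0,\qquad v|_{y=0,1}=0
\end{align*}
have a solution of frequency $k$ which grows like $e^{kt\im c}$.
\end{lem}

\begin{proof}
The function $\psi=(U-c)\int_0^y(U-c)^{-2}$ vanishes at both walls and satisfies $(U-c)\psi'-U'\psi=1$. Hence $(u,v,p)=e^{ik(x-ct)}(\psi',-ik\psi,-1)$ is a solution.
\end{proof}

A change of the profile can therefore produce a growth rate of order $k$. Enhanced dissipation only supplies the rate $\kappa^2=k^{2/3}$. Comparing these two rates does not exclude instability at high frequency, however small the change of the profile is.

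What is missing from this comparison is that the coupling acts only for a short time. To see this, replace the dissipation by a damping at the enhanced rate:
\begin{align*}
\dt r+ikzr+\kappa^2r=h.
\end{align*}
During its lifetime $\kappa^{-2}$ a mode moves a distance $\kappa=(1/k)^{-1/3}$ in vertical frequency. This is the resonant window of \cite{Zil} for the viscosity $1/k$. After a Laplace transform, solving the model amounts to division by an affine function $S$. Bounds of the following kind are familiar from velocity averaging \cite{GLPS}.

\begin{lem}
\label{lem:gain}
Let $k\ge1$ and $\mu\le\kappa$, and let $S(z)=S(0)+ikz$ with $\re S(0)\ge\kappa^2/2$. Then
\begin{align}
\label{eq:gain1}
\|(\zeta/S)'\|+\kappa\|\zeta/S\|&\lesssim(k\mu)^{-1/2}\|\zeta\|_{(1)}&&\text{for }\zeta\in H^1,\\
\label{eq:gain2}
\Big|\int_0^1\frac{b\,\zeta}{S}\,dz\Big|&\lesssim(k\mu)^{-1}\|b\|_{(1)}\|\zeta\|_{(1)}&&\text{for }b\in H^1_0,\ \zeta\in H^1.
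\end{align}
\end{lem}

\begin{proof}
For some real $c$ we have $|S|\gtrsim\kappa^2(1+\kappa|z-c|)$, so that $\kappa\|S^{-1}\|+k\|S^{-2}\|\lesssim k^{-1/2}$. The left-hand side of \eqref{eq:gain1} is thus bounded by a multiple of $\kappa^{-2}\|\zeta'\|+k^{-1/2}\|\zeta\|_{L^\infty}$. Now use \eqref{eq:sup} and $\mu\le\kappa$.

For \eqref{eq:gain2} extend $g=b\zeta$ by zero to an element of $H^1(\R)$, with Fourier transform $\hat g$. Since $1/S=\int_0^\infty e^{-St}dt$, the Cauchy-Schwarz inequality and Plancherel's theorem give
\begin{align*}
\Big|\int_0^1\frac gS\,dz\Big|\le\int_0^\infty|\hat g(kt)|\,dt\lesssim\Big(\int_0^\infty\frac{dt}{\mu^2+k^2t^2}\Big)^{1/2}k^{-1/2}\|g\|_{(1)}\lesssim k^{-1}\mu^{-1/2}\|g\|_{(1)}.
\end{align*}
Finally, $\|g\|_{(1)}\lesssim\mu^{-1/2}\|b\|_{(1)}\|\zeta\|_{(1)}$ by \eqref{eq:sup}.
\end{proof}

The time integral in the last display is, after rescaling, the one which defines the multiplier $A$ in \cite{Zil}. It gains the factor $1/k$, which is exactly the derivative lost in Lemma \ref{lem:loss}. A related gain underlies the work of Han-Kwan and Rousset \cite{HR} on the quasineutral limit. Three questions remain:
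\begin{enumerate}
\item[Q1] Does this gain survive the no-slip condition, uniformly in $k$ and $\nu$?
\item[Q2] Can all nonlinear terms, including the transport by $u$, be put in a form to which the gain applies?
\item[Q3] Do the resulting bounds control the limit $\nu\to0$ for all times?
\end{enumerate}
Section \ref{sec:linear} answers Q1, and Section \ref{sec:nonlinear} answers Q2 and Q3.

\section{Mixing Recovers the Lost Derivative}
\label{sec:linear}
In this section the frequency $k$ is fixed, so that $\nabla=(i\alpha,\p_z)$, and we omit tildes. By complex conjugation we may assume that $k\ge0$. The Laplace transform of \eqref{eq:lin} with $\phi_{in}=0$ is
\begin{align}
\label{eq:res}
\nabla^\perp\big((\lambda+ikz)\phi\big)-2ik\phi e_1-\Delta w+G=F,\qquad\curl G=0.
\end{align}

\begin{thm}
\label{thm:res}
There exists $\gamma\in(0,\frac1{20}]$ such that for all $\nu\in[0,1]$, $k\in\R$, $\re\lambda\ge-\gamma$ and $F\in L^2$, problem \eqref{eq:res} has a unique solution $\phi\in H^3\cap H^2_0$, $G\in L^2$. It satisfies
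\begin{align}
\label{eq:resest}
\|\rho\nabla^2w\|+\mu\|\nabla w\|+\|G\|_{Z_k}\lesssim\|F\|_{Z_k}.
\end{align}
\end{thm}

We first collect some facts on the Stokes operator. Let $\PP$ be the orthogonal projection of $L^2$ onto $\nabla^\perp H^1_0$. Its kernel consists of the curl-free fields, so \eqref{eq:res} implies
\begin{align}
\label{eq:G}
G=(1-\PP)(F+\Delta w+2ik\phi e_1).
\end{align}
The operator $\St=-\PP\Delta$ with domain $\nabla^\perp(H^3\cap H^2_0)$ is self-adjoint on $\nabla^\perp H^1_0$ and has compact resolvent. Its form domain is $\nabla^\perp H^2_0$, and
\begin{align}
\label{eq:poincare}
\mu^2\|\phi\|\le\mu\|w\|\le\|\nabla w\|=\|\omega\|=\|\St^{1/2}w\|.
\end{align}
After applying $\PP$, the left-hand side of \eqref{eq:res} is a bounded perturbation of $\St w$. By the Fredholm alternative it therefore suffices to prove \eqref{eq:resest} as an a priori estimate.

The boundary conditions on $\phi$ imply
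\begin{align}
\label{eq:moments}
\int_0^1\omega H_0=\int_0^1\omega H_1=0,\qquad H_0(z)=\frac{\sinh\alpha(1-z)}{\sinh\alpha},\quad H_1(z)=H_0(1-z),
\end{align}
where $H_0=1-z$ if $\alpha=0$. Since $\phi''=\omega+\alpha^2\phi$,
\begin{align}
\label{eq:entries}
\text{the entries of $\nabla^2w$ are linear combinations of those of $\nabla\omega$ and $\alpha^2w$.}
\end{align}
Finally, we have the uniform bound
\begin{align}
\label{eq:stokes}
\|\nabla^2w\|\lesssim\|\St w\|.
\end{align}
To see this, let $\omega_h=\omega(0)H_0+\omega(1)H_1$, so that $\St w=-\nabla^\perp(\omega-\omega_h)$. By \eqref{eq:moments} we have $\|\omega_h\|\le\|\omega-\omega_h\|$. Hence $\|\nabla\omega_h\|\lesssim\mu\|\omega_h\|\le\|\nabla(\omega-\omega_h)\|$, and \eqref{eq:stokes} follows from \eqref{eq:poincare} and \eqref{eq:entries}.

\subsection{Dominant Dissipation}
\label{sec:dissipation}
We begin with the frequencies for which energy estimates suffice.

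\begin{proof}[Proof of Theorem \ref{thm:res} for $\kappa\le\max(6,\alpha)$]
Here $\jk\le216\mu^3$ and $\rho\approx1$, so that $\|\cdot\|_{Z_k}\approx\|\cdot\|$.

Since $\phi\in H^2_0$, it extends to a $1$-periodic $H^2$ function, with frequencies $\xi\in2\pi\Z$. For these,
\begin{align*}
k|\xi|\le\tfrac9{10}(\xi^2+\alpha^2)^2,
\end{align*}
because either $k\le216<\frac9{10}(2\pi)^3$ or $k\le\alpha^3$. Thus $k|\int\phi\bar\phi'|\le\frac9{10}\|\omega\|^2$. The first two terms of \eqref{eq:res} equal $(\lambda+ikz)w-ik\phi e_1$, so testing with $w$ gives
\begin{align*}
\re\lambda\,\|w\|^2+\tfrac1{10}\|\omega\|^2\le\|F\|\|w\|.
\end{align*}
By \eqref{eq:poincare} and $\gamma\le\frac1{20}$ we obtain $\mu^3\|\phi\|+\mu^2\|w\|+\mu\|\omega\|\lesssim\|F\|$.

Next we test with $\St w$. The first term of \eqref{eq:res} contributes $\int(\lambda+ikz)|\omega|^2+2ik\int\phi'\bar\omega$. Taking real parts,
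\begin{align*}
\|\St w\|^2\le(\|F\|+2k\|\phi\|)\|\St w\|+\gamma\|\omega\|^2+2k\|w\|\|\omega\|.
\end{align*}
Hence $\|\St w\|\lesssim\|F\|$, and we conclude by \eqref{eq:stokes} and \eqref{eq:G}.
\end{proof}

\subsection{Dominant Shear}
\label{sec:shear}
Now let $\kappa>\max(6,\alpha)$. Then $k=\kappa^3$, $\mu\le\kappa$, $\rho=\beta+\mu/\kappa$ and $|\rho'|=|\beta'|\le\kappa\rho$. We set
\begin{align*}
s=\lambda+\alpha^2+ikz,\qquad S=s+\kappa^2,\qquad\sigma=|s|+\kappa^2,\qquad d_j=\sigma(j)\quad(j=0,1).
\end{align*}
Lemma \ref{lem:gain} applies to $S$, and $|S|\approx\sigma$. We also introduce
\begin{gather*}
B(\omega,\varphi)=\int_0^1(\omega'\varphi'+s\omega\varphi),\qquad\ell_F(\varphi)=-\int_0^1(F_1\varphi'+i\alpha F_2\varphi),\\
\|\varphi\|_\pm=\|\rho^{\pm1}\varphi'\|+\kappa\|\rho^{\pm1}\varphi\|\approx\|(\rho^{\pm1}\varphi)'\|+\kappa\|\rho^{\pm1}\varphi\|.
\end{gather*}
The curl of \eqref{eq:res} is $s\omega-\omega''=\curl F$, that is,
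\begin{align}
\label{eq:vort}
B(\omega,\varphi)=\ell_F(\varphi)\qquad\text{for all }\varphi\in H^1_0.
\end{align}
The first lemma is a weighted form of the standard enhanced dissipation estimate, see for instance \cite{CLWZ}.

\begin{lem}
\label{lem:neumann}
Let $\gamma$ be sufficiently small, and let $\ell$ be a linear functional on $H^1$ with $|\ell(\varphi)|\le\|\varphi\|_-$. Then there is a unique $g\in H^1$ such that $B(g,\varphi)=\ell(\varphi)$ for all $\varphi\in H^1$, and $\|g\|_+\lesssim1$.
\end{lem}

\begin{proof}
Again an a priori estimate suffices. We first prove it with $\rho$ replaced by $1$. Write $\im s=k(z-c)$ and let
\begin{align*}
\theta=\max\big(-1,\min(1,\kappa(z-c))\big),\qquad n=\|g'\|+\kappa\|g\|.
\end{align*}
The real part of the equation with $\varphi=\bar g$ and the imaginary part with $\varphi=\theta\bar g$ give
\begin{align*}
\|g'\|^2\le n+\gamma n^2,\qquad\int k(z-c)\theta|g|^2\lesssim n+n\|g'\|.
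\end{align*}
The function $k(z-c)\theta$ is non-negative, and it is at least $\kappa^2/16$ on half of any interval of length $1/\kappa$. Poincar\'e's inequality on such intervals yields
\begin{align*}
n^2\lesssim\|g'\|^2+\int k(z-c)\theta|g|^2\lesssim n+\gamma n^2+n(n+\gamma n^2)^{1/2}.
\end{align*}
For small $\gamma$ this implies $n\lesssim1$.

Now let $\rho_L=\beta+L\mu/\kappa$ with $L\ge2$. Then $|\rho_L'|\le\kappa\rho_L/L$ and
\begin{align*}
B(\rho_Lg,\varphi)=\ell(\rho_L\varphi)+\int\rho_L'(g\varphi'-g'\varphi).
\end{align*}
By the unweighted estimate, $n_L=\|\rho_Lg'\|+\kappa\|\rho_Lg\|$ satisfies $n_L\lesssim L+n_L/L$. We conclude by fixing $L$ large.
\end{proof}

The boundary layers are described by Romanov's function
\begin{align*}
A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\operatorname{Ai}(t)\,dt,\qquad A_0'''=i\zeta A_0'.
\end{align*}
We quote the following facts from \cite{Rom}, \cite[Lemmas 8.1 and 8.2]{CLWZ} and \cite[Lemma 9.8]{CWZ}.

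\begin{lem}
\label{lem:airy}
There exist $\delta_0,c>0$ such that $A_0$ has no zeros in the half-plane $\im\zeta\le\delta_0$, and in this half-plane
\begin{align*}
\re\frac{A_0'}{A_0}\le-\max\Big(\frac25,\ c(1+|\zeta|)^{1/2}\Big),\qquad\Big|\frac{A_0^{(j)}}{A_0}\Big|\lesssim(1+|\zeta|)^{j/2}\quad(j=1,2).
\end{align*}
\end{lem}

Concerning the constant $\frac25$, the cited result is that $\sup\{\re A_0'/A_0:\im\zeta\le\delta\}$ is continuous for small $\delta\ge0$ and equals $-0.4843\ldots$ at $\delta=0$. We fix $\gamma\le\min(\delta_0,\frac1{20})$ such that Lemma \ref{lem:neumann} holds.

\begin{proof}[Proof of Theorem \ref{thm:res} for $\kappa>\max(6,\alpha)$]
By homogeneity we may assume that $F=F^r+F^s$ with
\begin{align*}
\|\rho F^r\|\le1,\qquad\|F^s\|_{W_k}\le(k\mu)^{1/2}.
\end{align*}
Since $\alpha\le\kappa$, we have $|\ell_{F^r}(\varphi)|\lesssim\|\varphi\|_-$. For the smooth part let $h=\curl F^s$. Then
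\begin{align}
\label{eq:h}
\ell_{F^s}(\varphi)=\int h\varphi-[F^s_1\varphi]_0^1,\qquad\mu\|h\|+\|\beta h\|_{(1)}\lesssim(k\mu)^{1/2}.
\end{align}
As $h\in L^2$, the $H^1$ function $\beta h$ vanishes at the walls.

\underline{Step 1 (the Neumann problem):}
Let $g$ solve $B(g,\varphi)=\ell_F(\varphi)$ for all $\varphi\in H^1$. We claim that
\begin{align}
\label{eq:g}
\|g\|_+\lesssim1.
\end{align}
We subtract the solution $r=\beta h/(\rho S)$ of the model problem. By \eqref{eq:gain1} and \eqref{eq:h}, $\|r\|_+\lesssim1$. Since $h=Sr+\mu h/(\kappa\rho)$,
\begin{align*}
B(g-r,\varphi)=\ell_{F^r}(\varphi)+\int(\kappa^2r\varphi-r'\varphi')+\int\frac{\mu h}{\kappa\rho}\varphi-[F^s_1\varphi]_0^1.
\end{align*}
The first two terms are $O(\|\varphi\|_-)$. So is the third, since $\kappa^{-2}\mu\|h\|\lesssim(\mu/\kappa)^{1/2}\le1$. For the last term we use $\rho(j)=\mu/\kappa$ and the trace inequality:
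\begin{align*}
|F^s(j)|\lesssim\mu^{-3/2}\|F^s\|_{W_k}\le k^{1/2}/\mu,\qquad|\varphi(j)|\lesssim\frac\mu\kappa\,\kappa^{-1/2}\|\varphi\|_-=\mu k^{-1/2}\|\varphi\|_-.
\end{align*}
Lemma \ref{lem:neumann} now gives \eqref{eq:g}.

\underline{Step 2 (gain by mixing):}
Let $\Omega$ be any solution of \eqref{eq:vort} with $\|\Omega\|_+\lesssim1$. We claim that
\begin{align}
\label{eq:damp1}
\Big|\int\Omega\beta\zeta\Big|&\lesssim(k\mu)^{-1/2}\|\zeta\|_{(1)}&&\text{for }\zeta\in H^1,\\
\label{eq:damp2}
\Big|\int\Omega\zeta\Big|&\lesssim k^{-1/2}\mu^{-3/2}\|\zeta\|_{(2)}&&\text{for }\zeta\in H^2\cap H^1_0.
\end{align}
Choose $\varphi=\beta\zeta/S\in H^1_0$ in \eqref{eq:vort}. Then
\begin{align*}
\int\Omega\beta\zeta=\int(\kappa^2\Omega\varphi-\Omega'\varphi')+\ell_{F^r}(\varphi)+\int\frac{\beta h\,\zeta}{S}.
\end{align*}
Since $\beta\le\rho$ and $|\beta'|\le\kappa\rho$, estimate \eqref{eq:gain1} shows that $\|\varphi\|_-\lesssim(k\mu)^{-1/2}\|\zeta\|_{(1)}$. This controls the first two terms. The last one is controlled by \eqref{eq:gain2} and \eqref{eq:h}. This proves \eqref{eq:damp1}, and \eqref{eq:damp2} follows by \eqref{eq:hardy}.

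\underline{Step 3 (the slip of the Neumann solution):}
The moments $I_j=\int gH_j$ satisfy
\begin{align}
\label{eq:I}
|I_j|\lesssim\frac{k^{1/2}}{\mu d_j}.
\end{align}
We prove this for $j=0$. For $j=1$ one replaces $z$ by $z-1$. Writing $S(0)=S-ikz$ and using $H_0$ as a test function,
\begin{align*}
S(0)I_0=\int(\kappa^2gH_0-g'H_0')+\ell_{F^r}(H_0)+\ell_{F^s}(H_0)-ik\int g\,zH_0.
\end{align*}
We have $|\p_z^nH_0|\lesssim\mu^ne^{-\mu z}$ for $n\le2$, and $\int e^{-2\mu z}\rho^{-2}\lesssim\kappa/\mu^2$. Hence $\|H_0\|_-\lesssim k^{1/2}/\mu$, which bounds the first two terms. The third is at most a multiple of $\|F^s\|\|H_0\|_{(1)}\lesssim k^{1/2}\mu^{-3/2}\mu^{1/2}$. For the fourth, $zH_0$ vanishes at both walls and $\|zH_0\|_{(2)}\lesssim\mu^{1/2}$, so \eqref{eq:damp2} gives the same bound. Since $|S(0)|\approx d_0$, we obtain \eqref{eq:I}.

\underline{Step 4 (boundary layers):}
Let $\eta(z)=s(z)/(i\kappa^2)$, so that $\eta'=\kappa$ and $\im\eta=\im(-\bar\eta)\le\delta_0$. Define
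\begin{align*}
P_0(z)=\frac{A_0(\eta(z))}{A_0(\eta(0))},\qquad P_1(z)=\overline{\left(\frac{A_0(-\bar\eta(z))}{A_0(-\bar\eta(1))}\right)}.
\end{align*}
Then $P_j'''=sP_j'$ and $P_j(j)=1$. We state the bounds for $P_0$. Those for $P_1$ are obtained by replacing $z$ by $1-z$ and exchanging the indices.

Since $s$ is affine, $\int_0^z\sigma^{1/2}\gtrsim d_0^{1/2}z$. Moreover $\sigma\le d_0(1+\kappa z)$ and $\kappa\le d_0^{1/2}$. Lemma \ref{lem:airy} therefore gives, with $m=\frac25\kappa$ and a new constant $c>0$,
\begin{align}
\label{eq:P}
|P_0(z)|\le e^{-mz},\qquad|\p_z^nP_0(z)|\lesssim d_0^{n/2}e^{-cd_0^{1/2}z}\quad(n\le2).
\end{align}
As $\rho\le\frac\mu\kappa(1+\kappa z)$, it follows that
\begin{align}
\label{eq:Pnorm}
\|P_j'\|_+\lesssim\frac\mu\kappa\,d_j^{3/4}.
\end{align}

We next show that the matrix $\Lambda_{ij}=\int H_iP_j'$ is uniformly invertible. Integrating by parts,
\begin{align*}
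\Lambda_{00}=-1-\int P_0H_0',\qquad\Lambda_{10}=P_0(1)-\int P_0H_1'.
\end{align*}
Using $H_0'\le0\le H_1'$ and the first bound in \eqref{eq:P}, and integrating by parts again, we get
\begin{align*}
2\ge|\Lambda_{jj}|\ge a_0:=m\int e^{-mz}H_0,\qquad|\Lambda_{10}|,|\Lambda_{01}|\le a_1:=2e^{-m}+m\int e^{-mz}H_1.
\end{align*}
The substitution $z=\frac12-t$ gives
\begin{align*}
a_0-a_1=2me^{-m/2}\int_0^{1/2}\sinh(mt)\frac{\sinh\alpha t}{\sinh(\alpha/2)}\,dt-2e^{-m}.
\end{align*}
The quotient is decreasing in $\alpha$, so we obtain a lower bound by replacing $\alpha$ with $\kappa$. The integral then equals
\begin{align*}
\frac{\kappa\sinh(m/2)\coth(\kappa/2)-m\cosh(m/2)}{\kappa^2-m^2}.
\end{align*}
Since $\coth\ge1$ and $m\ge\frac{12}5$,
\begin{align*}
a_0-a_1\ge\frac m{\kappa+m}-\Big(\frac m{\kappa-m}+2\Big)e^{-m}\ge\frac27-\frac83e^{-12/5}>\frac1{25}.
\end{align*}
Hence $|\det\Lambda|\ge a_0^2-a_1^2\ge25^{-2}$. In addition, the second bound in \eqref{eq:P} and $|H_1'|\lesssim\mu e^{-\mu(1-z)}$ give $|\Lambda_{10}|\lesssim d_0^{-1/2}$, and likewise $|\Lambda_{01}|\lesssim d_1^{-1/2}$.

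In particular $P_0'$ and $P_1'$ are independent. The difference $\omega-g$ solves the same homogeneous second order equation as they do, so $\omega=g+c_0P_0'+c_1P_1'$. By \eqref{eq:moments}, $\sum_j\Lambda_{ij}c_j=-I_i$. Cramer's rule and \eqref{eq:I} yield
\begin{align*}
|c_0|\lesssim\frac{k^{1/2}}\mu\big(d_0^{-1}+d_1^{-3/2}\big)\lesssim\frac{k^{1/2}}{\mu d_0},
\end{align*}
where we used $d_0\le d_1+k\le2d_1^{3/2}$. The analogous bound holds for $c_1$. By \eqref{eq:Pnorm} we have $\|c_jP_j'\|_+\lesssim\kappa^{1/2}d_j^{-1/4}\le1$, and therefore
\begin{align*}
\|\omega\|_+\lesssim1.
\end{align*}
As $\mu\le\kappa\rho$, this bounds $\mu\|\omega\|$. By \eqref{eq:poincare} and \eqref{eq:entries} we have proved the part of \eqref{eq:resest} which concerns $w$.

\underline{Step 5 (the stream function):}
We may now apply Step 2 to $\omega$. In \eqref{eq:damp2} choose $\zeta\in H^2\cap H^1_0$ with $\Delta\zeta=\bar\phi$. Then $\int\omega\zeta=\|\phi\|^2$ and $\|\zeta\|_{(2)}\lesssim\|\phi\|$. In \eqref{eq:damp1} choose $\zeta=\beta\bar\phi$, and note that
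\begin{align*}
-\re\int\omega\beta^2\bar\phi\ge\|\beta\phi'\|^2-2\mu\|\phi\|\|\beta\phi'\|,\qquad\|\beta\phi\|_{(1)}\le\|\beta\phi'\|+2\mu\|\phi\|.
\end{align*}
Together these two choices give
\begin{align}
\label{eq:phi}
\mu\|\phi\|+\|\beta\phi'\|\lesssim(k\mu)^{-1/2}.
\end{align}

\underline{Step 6 (the pressure):}
From \eqref{eq:G}, \eqref{eq:phi} and $\rho\ge\mu/\kappa$ we first get the crude bound
\begin{align}
\label{eq:crude}
\|F\|+\|G\|\lesssim(\kappa/\mu)^{3/2}=\mu^{-2}(k\mu)^{1/2}.
\end{align}
By \eqref{eq:res}, $\curl G=0$ and $\dive(G-F)=-2k\alpha\phi$. For $\Gamma_\pm=G_1\pm i(G_2-F_2)$ this reads
\begin{align*}
(\p_z\mp\alpha)\Gamma_\pm=b^r+b^s,\qquad b^r=\alpha(iF^r_2\mp F^r_1),\quad b^s=\alpha(iF^s_2\mp F^s_1\mp2ik\phi).
\end{align*}
Here $\|\beta b^r\|\lesssim\mu$, and $\mu\|b^s\|+\|\beta(b^s)'\|\lesssim(k\mu)^{1/2}$ by \eqref{eq:phi}. Let $T_\pm$ be the right inverse of $\p_z\mp\alpha$ given by integration against the non-increasing exponential kernel. It satisfies $\|T_\pm b\|_{(1)}\lesssim\|b\|$.

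For $\Gamma^s=T_\pm b^s$, differentiating the equation once gives $\|\Gamma^s\|_{W_k}\lesssim(k\mu)^{1/2}$. For the rough part set
\begin{align*}
J(z)=\int_{1/2}^zb^r1_{\{\beta<1\}},\qquad\Gamma^r=J+T_\pm\big(b^r1_{\{\beta=1\}}\pm\alpha J\big),
\end{align*}
so that $(\p_z\mp\alpha)\Gamma^r=b^r$. By Hardy's inequality, $\|J\|\le2\|\chi b^r1_{\{\beta<1\}}\|\lesssim1$, and hence $\|\Gamma^r\|\lesssim1$.

The remainder $\Gamma_\pm-\Gamma^r-\Gamma^s$ is a multiple of $e^{\pm\alpha z}$. Its $W_k$ norm is thus at most $3\mu^2$ times its $L^2$ norm, which by \eqref{eq:crude} gives the bound $C(k\mu)^{1/2}$. Therefore $\|\Gamma_\pm\|_{Z_k}\lesssim1$, and $\|G\|_{Z_k}\lesssim1$ follows.
\end{proof}

\subsection{The Initial Value Problem}
\label{sec:ivp}
In the nonlinear problem the force contains products of $\nabla w$ and $G$. To keep these in $Z_k$ we need $\nabla w\in L^\infty W$. For this bound we can afford to lose horizontal derivatives, so it will follow from the theory of the Stokes equations. The weight $\chi$ in $W$ and the time regularity $\frac23<\frac34$ leave room for an initial layer, which is why no compatibility condition is needed.

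For functions of $(t,z)$ we define
\begin{align*}
[F]_k&=\|F\|_{H^{2/3}L^2}+\|F\|_{L^2W}+\|F'|_{t=0}\|+\jk\|F|_{t=0}\|,\\
|F|_{\cF,k}&=\jk^3\|F\|_{L^2Z_k}+[F]_k,\\
|b|_{\cB,k}&=\jk^3\|\rho b\|_{L^2L^\infty}+\|b\|_{H^{2/3}H^1}+\|b\|_{L^\infty W}+\jk\|b|_{t=0}\|_{H^1}.
\end{align*}
For real functions of $(t,x,z)$ and integers $n\ge1$, the spaces of forces and of coefficients are given by
\begin{align*}
\|F\|_{\cF^n}^2=\int_\R\jk^{2n}|e^{\gamma t}\tilde F(k)|_{\cF,k}^2\,dk,\qquad\|b\|_{\cB^n}^2=\int_\R\jk^{2n}|e^{\gamma t}\tilde b(k)|_{\cB,k}^2\,dk.
\end{align*}
These norms depend on $\nu$ through $\rho$ and $Z_k$. From here on constants may depend on $n$.

\begin{thm}
\label{thm:ivp}
Let $\nu\in[0,1]$, $n\ge1$ and $F\in\cF^n$, and let $\phi_{in}\in H^{n+6}$ satisfy $\phi_{in}=\p_z\phi_{in}=0$ on the walls. Then \eqref{eq:lin} has a unique solution with $(u,v)\in L^2H^2\cap H^1L^2$, and
\begin{multline*}
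\|\nabla w\|_{\cB^n}+\|\nabla^2w\|_{\cF^n}+\|G\|_{\cF^n}+\sup_{t\ge0}e^{\gamma t}\|(u,v)(t)\|_{H^2\cap W^{1,\infty}}\\
\lesssim\|F\|_{\cF^n}+\|\phi_{in}\|_{H^{n+6}}.
\end{multline*}
\end{thm}

\begin{proof}
For fixed $k$ the generator is a bounded perturbation of $-\St$. Hence there is a unique strong solution, which grows at most exponentially and depends measurably on $k$. We multiply $\phi$, $w$, $\omega$, $F$ and $G$ by $e^{\gamma t}$ without changing their names. Then
\begin{align}
\label{eq:stokesform}
\dt w-\Delta w+G=E:=F+L,\qquad L=\gamma w-ikzw+ik\phi e_1.
\end{align}
Let
\begin{align*}
\cM=|F|_{\cF,k}+\sum_{j\le4}\jk^{6-j}\|\p_z^j\phi_{in}\|.
\end{align*}
We will show that
\begin{align}
\label{eq:goal}
|\nabla w|_{\cB,k}+|\nabla^2w|_{\cF,k}+|G|_{\cF,k}+\jk^2\big(\|\omega\|_{L^\infty L^2}+\|\dt w\|_{L^2L^2}\big)\lesssim\cM.
\end{align}
This implies the theorem by integration in $k$. For the bound on $(u,v)$, note that \eqref{eq:goal} controls $\jk^2\|\phi\|_{L^\infty H^2}+\|\phi\|_{L^\infty H^3}$, and that $\|\cM\|_{L^1_k}\lesssim\|\jk\cM\|_{L^2_k}$. The terms of \eqref{eq:goal} which involve $w$ at $t=0$ are bounded by $\cM$ by definition.

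\underline{Step 1 (highest horizontal regularity):}
In the unweighted problem we subtract $e^{-t}\phi_{in}$ from $\phi$. This removes the initial data and adds to the force a term of $L^2(0,1)$ norm $O(e^{-t}\jk^{-3}\cM)$. By Theorem \ref{thm:res} the resolvent is holomorphic in $\re\lambda>-\gamma$ and obeys \eqref{eq:resest} there. The Paley-Wiener theorem then gives, for the weighted unknowns,
\begin{align*}
\|\rho\nabla^2w\|_{L^2L^2}+\mu\|\nabla w\|_{L^2L^2}+\|G\|_{L^2Z_k}\lesssim\jk^{-3}\cM.
\end{align*}
As $|\rho'|\le\mu$, the left-hand side also controls $\|\rho\nabla w\|_{L^2L^\infty}$. By \eqref{eq:sup}, \eqref{eq:stokesform} and $\frac d{dt}\|\omega\|^2=2\re\langle\dt w,\St w\rangle$, we deduce
\begin{align}
\label{eq:lower}
\|(F,G,L,\nabla^2w,\dt w)\|_{L^2L^2}+\|\omega\|_{L^\infty L^2}\lesssim\jk^{-2}\cM.
\end{align}
In particular $[L]_k\lesssim\jk\|w\|_{H^1L^2\cap L^2H^2}+\cM\lesssim\cM$, and so $[E]_k\lesssim\cM$. Since $\mu\le\jk$, the quantities in \eqref{eq:lower} remain $O(\cM)$ after multiplication by $\mu^2$.

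\underline{Step 2 (time regularity):}
The function $w^*=w-e^{-t}w_{in}$ vanishes initially and solves
\begin{align*}
\dt w^*+\St w^*=\PP\big(E-e^{-t}E|_{t=0}\big)+e^{-t}Y,\qquad Y=\PP\big(E|_{t=0}+\Delta w_{in}+w_{in}\big).
\end{align*}
We extend everything by zero to $t<0$. The first term on the right has zero trace, so it stays in $H^{2/3}L^2$. For $a\ge1$ and real $\vartheta$ we have $a\le|a+i\vartheta|$ and $a^{1/2}|\vartheta|\le|\vartheta|^{1/2}|a+i\vartheta|$, as well as
\begin{align*}
\int_\R\frac{a^2(1+\vartheta^2)^{2/3}+a\vartheta^2}{(a^2+\vartheta^2)(1+\vartheta^2)}\,d\vartheta\lesssim a^{1/3}.
\end{align*}
The spectral theorem for $\St\ge1$ and the Fourier transform in time therefore give
\begin{align*}
\|\St w^*\|_{H^{2/3}L^2}+\|\St^{1/2}\dt w^*\|_{L^2L^2}\lesssim\|E\|_{H^{2/3}L^2}+\|\St^{1/6}Y\|.
\end{align*}

To bound the last term, note that for $b\in H^1$ we have $\PP b=\nabla^\perp\Pi$, where $\Pi\in H^2\cap H^1_0$ solves $\Delta\Pi=\curl b$. Hence $\|\PP b\|_{(1)}\lesssim\|\Pi\|_{(2)}\lesssim\|b\|_{(1)}$. In particular $Y=\nabla^\perp\Pi$ with $\|\Pi\|_{(2)}+\|\nabla\Pi\|_{L^\infty}\lesssim\cM$. For $0<\epsilon<\frac14$ let $\theta_\epsilon$ be a smooth cut-off at scale $\epsilon$ which equals one near the walls. Since $|\Pi|\lesssim\chi\cM$,
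\begin{align*}
\|\nabla^\perp(\theta_\epsilon\Pi)\|\lesssim\epsilon^{1/2}\cM,\qquad\|\St^{1/2}\nabla^\perp((1-\theta_\epsilon)\Pi)\|\lesssim\epsilon^{-1/2}\cM.
\end{align*}
Choosing $\epsilon\approx a^{-1/2}$, we see that the spectral projection of $Y$ onto $\{\St\ge a\}$ has norm $O(a^{-1/4}\cM)$. Summing over dyadic $a$ gives $\|\St^{1/6}Y\|\lesssim\cM$.

By \eqref{eq:poincare}, \eqref{eq:stokes} and $G=(1-\PP)(E+\Delta w)$ we conclude that
\begin{align}
\label{eq:time}
\|\nabla w\|_{H^{2/3}H^1}+\|(\nabla^2w,G)\|_{H^{2/3}L^2}+\|\dt\omega\|_{L^2L^2}\lesssim\cM.
\end{align}
The same formula for $G$ bounds the terms of $[G]_k$ at $t=0$, since $\PP$ is bounded for both $\|\cdot\|$ and $\|\cdot\|_{(1)}$.

\underline{Step 3 (vertical regularity):}
The curl of \eqref{eq:stokesform} is $\dt\omega-\Delta\omega=\curl E$. By \eqref{eq:lower} and \eqref{eq:time} it follows that $\|\omega''\|_{L^2L^2}\lesssim\cM$. We differentiate the equation twice in $z$ and test with $\chi_\epsilon^2\bar\omega''$, where $\chi_\epsilon=\max(\chi-\epsilon,0)$. This is justified by interior regularity for the heat equation, and it gives
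\begin{align*}
\frac d{dt}\|\chi_\epsilon\omega''\|^2+\|\chi_\epsilon\nabla\omega''\|^2\lesssim\|\omega''\|^2+\|\chi E''\|^2.
\end{align*}
Integrating in time and letting $\epsilon\to0$, we obtain $\|\omega\|_{L^\infty W}+\|\nabla\omega\|_{L^2W}\lesssim\cM$. By \eqref{eq:entries} and \eqref{eq:lower} this bounds $\|\nabla^2w\|_{L^2W}$.

For the two remaining terms we use the inequality
\begin{align}
\label{eq:interp}
\mu\|\chi b'\|\lesssim\|\chi b''\|+\mu^2\|b\|,
\end{align}
which follows from an integration by parts. First,
\begin{align*}
\|\chi\p_z^2\nabla w\|\lesssim\|\chi\omega''\|+\mu\|\chi\omega'\|+\mu^2\|\omega\|,
\end{align*}
so \eqref{eq:lower}, \eqref{eq:time} and \eqref{eq:interp} give $\|\nabla w\|_{L^\infty W}\lesssim\cM$. Second, $G_1'=i\alpha G_2$ and $G_2'=E_2'+i\alpha(E_1-G_1)$. Differentiating once more and using \eqref{eq:interp},
\begin{align*}
\|G\|_W\lesssim\|E\|_W+\mu^2(\|E\|+\|G\|).
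\end{align*}
Thus $\|G\|_{L^2W}\lesssim\cM$, which completes the proof of \eqref{eq:goal}.
\end{proof}

\section{The Nonlinear Equations and their Hydrostatic Limit}
\label{sec:nonlinear}
In the coordinates $(x,y)$ the nonlinearity contains $u\p_xw$, which Theorem \ref{thm:ivp} does not control in $\cF^n$. We therefore regard the perturbation $(u,v)$ as a function of $(t,x,z)$, where
\begin{align}
\label{eq:crocco}
y=z-u(t,x,z).
\end{align}
The walls remain at $z=0$ and $z=1$. With $f=1-\p_zu$ and $q=\nu\p_xu$ we define
\begin{gather*}
D_x=\p_x+\frac{\p_xu}f\p_z,\qquad D_y=\frac1f\p_z,\qquad\cL=\nu^2D_x^2+D_y^2,\\
K=\begin{pmatrix}f&q\\q&(1+q^2)/f\end{pmatrix},\qquad M=\begin{pmatrix}f&0\\q&1\end{pmatrix}.
\end{gather*}

\begin{lem}
\label{lem:crocco}
Let $(u,v)\in L^\infty W^{1,\infty}\cap L^2H^2\cap H^1L^2$ vanish on the walls, and let $|\p_zu|\le\frac12$. Then $(u,v)$ is divergence-free in $(x,y)$ if and only if it is divergence-free in $(x,z)$. If this holds and
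\begin{align}
\label{eq:nonlin}
(\dt+z\p_x)w+ve_1+KG=M\cL w,\qquad\curl G=0,
\end{align}
then $(u,v)$, as a function of $(t,x,y)$, is a strong solution of \eqref{eq:scaled}.
\end{lem}

\begin{proof}
The chain rule applies at this regularity, by mollification. From \eqref{eq:crocco}, the derivatives of $z$ with respect to $t$, $x$ and $y$ are $\dt u/f$, $\p_xu/f$ and $1/f$. Hence $D_x$ and $D_y$ are the derivatives in the original coordinates. The first claim follows from
\begin{align*}
D_xu+D_yv=(\p_xu+\p_zv)/f.
\end{align*}
Let $a=(\dt+z\p_x)w+ve_1$. The material derivative is $\dt+z\p_x+(a_1/f)\p_z$. Applied to the total horizontal velocity $z$ it gives $a_1/f$. Applied to $\nu v$ it gives $a_2-qa_1/f$, since $\nu\p_zv=-q$.

For $\nu>0$ we write $G=(\p_xp,\nu^{-1}\p_zp)$. The two momentum equations in \eqref{eq:scaled} then read
\begin{align*}
\frac{a_1}f+G_1+\frac qfG_2=\cL w_1,\qquad a_2-\frac qfa_1+\frac{G_2}f=\cL w_2.
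\end{align*}
Multiplication by the invertible matrix $M$ turns this into \eqref{eq:nonlin}. For $\nu=0$, system \eqref{eq:nonlin} says that $G_2=0$, that $G_1=\p_xp$ is independent of $z$, and that the first of these equations holds. This is the hydrostatic system.
\end{proof}

Thus the convective terms have become linear. System \eqref{eq:nonlin} is \eqref{eq:lin} with the force
\begin{align}
\label{eq:N}
N_\nu(\phi,G)=(1-K)G+M\cL w-\Delta w=B_1(\nabla w)G+B_2(\nabla w)\nabla^2w.
\end{align}
Here $B_1$ and $B_2$ are rational functions which are independent of $\nu$, analytic near zero, and vanish at zero. Indeed, $\nu D_x$ and $D_y$ are combinations of the components of $\nabla$ with coefficients that are rational in $\nabla u$, and they reduce to these components when $\nabla u=0$. A single product estimate therefore answers Q2.

\begin{lem}
\label{lem:product}
For $n\ge1$ it holds that $\|bF\|_{\cF^n}\lesssim\|b\|_{\cB^n}\|F\|_{\cF^n}$.
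\end{lem}

\begin{proof}
The space $H^n(\R)$ is an algebra, and multiplication by $e^{-\gamma t}$ is bounded for $|\cdot|_{\cF,k}$. It thus suffices to show, for functions of $(t,z)$ and $k=l+l'$, that
\begin{align*}
|bF|_{\cF,k}\lesssim|b|_{\cB,l}|F|_{\cF,l'}.
\end{align*}
The Leibniz rule, $\beta\le\mu\chi$, $\|b\|_{L^\infty}+\|\chi b'\|_{L^\infty}\lesssim\|b\|_W$ and $\mu\|F\|_{L^\infty}\lesssim\|F\|_{W_k}$ give
\begin{align}
\label{eq:module}
\|bF\|_{W_k}\lesssim\|b\|_W\|F\|_{W_k},\qquad\text{and hence}\qquad\|bF\|_{Z_k}\lesssim\|b\|_W\|F\|_{Z_k}.
\end{align}
The term $[bF]_k$ is controlled by \eqref{eq:module} for $W_0$, the algebra property of $H^{2/3}(0,\infty)$ and $\jk\le2\langle l\rangle\langle l'\rangle$. For the leading term we distinguish two cases.

\underline{The case $|l|\le|k|/2$:}
The weights at the frequencies $k$ and $l'$ are comparable, so \eqref{eq:module} gives
\begin{align*}
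\jk^3\|bF\|_{L^2Z_k}\lesssim\|b\|_{L^\infty W}\langle l'\rangle^3\|F\|_{L^2Z_{l'}}.
\end{align*}

\underline{The case $|l|>|k|/2$:}
The function $\kappa\rho=\kappa\beta+\min(\kappa,\mu)$ is non-decreasing in $|k|$ and changes by a bounded factor when $k$ is doubled. Hence $\jk^3\rho_k\lesssim\langle l\rangle^3\rho_l$. Treating the whole product as a rough force,
\begin{align*}
\jk^3\|bF\|_{L^2Z_k}\lesssim\langle l\rangle^3\|\rho_lb\|_{L^2L^\infty}\|F\|_{L^\infty L^2},
\end{align*}
and $\|F\|_{L^\infty L^2}\lesssim\|F\|_{H^{2/3}L^2}$.
\end{proof}

Given $\phi_{in}$ and $F$, let $(\phi,G)$ be the solution of \eqref{eq:lin}, and set $\mathcal K_\nu(F)=N_\nu(\phi,G)$. Fixed points of $\mathcal K_\nu$ yield solutions of \eqref{eq:nonlin}.

\begin{thm}
\label{thm:fixed}
For every $n\ge1$ there exists $R_n>0$ such that the following holds for all $\nu\in[0,1]$. If $\phi_{in}$ is as in Theorem \ref{thm:ivp} and $\|\phi_{in}\|_{H^{n+6}}\le R_n$, then $\mathcal K_\nu$ maps the closed ball of radius $R_n$ in $\cF^n$ into itself, with Lipschitz constant at most $\frac12$. Its fixed point $F^\nu$ satisfies $\|F^\nu\|_{\cF^n}\lesssim\|\phi_{in}\|_{H^{n+6}}^2$.
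\end{thm}

\begin{proof}
Let $R\ge\|F\|_{\cF^n}+\|\phi_{in}\|_{H^{n+6}}$. By Theorem \ref{thm:ivp} and Lemma \ref{lem:product}, multiplication by an entry of $\nabla w$ is an operator of norm $O(R)$ on $\cF^n$. Also $\|\nabla w\|_{L^\infty}\lesssim R$. For small $R$ the power series of $B_1(\nabla w)$ and $B_2(\nabla w)$ thus converge both uniformly and in operator norm. They have operator norm $O(R)$ and are Lipschitz functions of $\nabla w\in\cB^n$. By \eqref{eq:N} and Theorem \ref{thm:ivp}, for two such forces $F$ and $F^*$,
\begin{align*}
\|\mathcal K_\nu(F)\|_{\cF^n}\lesssim R^2,\qquad\|\mathcal K_\nu(F)-\mathcal K_\nu(F^*)\|_{\cF^n}\lesssim R\|F-F^*\|_{\cF^n}.
\end{align*}
The first claim follows for small $R_n$, and the second from $\|F^\nu\|_{\cF^n}\le2\|\mathcal K_\nu(0)\|_{\cF^n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and of the first part of Theorem \ref{thm:limit}]
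For small $\delta$ the map $(x,y)\mapsto(x,y+u_{in})$ is a diffeomorphism of the channel. By the chain rule and Sobolev embedding, the data have a comparable $H^6$ norm as functions of $(x,z)$. The same holds in $H^{11}$ if they are small in that space. They remain admissible by the first identity in the proof of Lemma \ref{lem:crocco}.

The flux $\int_0^1u_{in}\,dz$ is constant and square integrable in $x$, so it vanishes. Hence $\phi_{in}=\int_0^zu_{in}$ satisfies the boundary conditions and $\p_x\phi_{in}=-v_{in}$. In particular,
\begin{align*}
\|\phi_{in}\|_{H^7}\lesssim\|(u_{in},v_{in})\|_{H^6}.
\end{align*}
Note that $\phi_{in}$ does not depend on $\nu$.

For every $\nu\in[0,1]$, Theorems \ref{thm:fixed} and \ref{thm:ivp} with $n=1$ give a solution of \eqref{eq:nonlin} which satisfies \eqref{eq:decay} in the variables $(x,z)$. For small $\delta$ we have $|\p_zu|\le\frac12$, and Lemma \ref{lem:crocco} gives a global strong solution of \eqref{eq:scaled}. The formulas for $D_x$ and $D_y$ show that \eqref{eq:decay} also holds in the variables $(x,y)$. For $\nu>0$, uniqueness of strong solutions of the two-dimensional Navier-Stokes equations is classical.
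\end{proof}

It remains to answer Q3. We show that the hydrostatic solution, with a corrected pressure, is almost a fixed point of $\mathcal K_\nu$.

\begin{proof}[Proof of the second part of Theorem \ref{thm:limit}]
Let $\epsilon=\|(u_{in},v_{in})\|_{H^{11}}$, so that $\|\phi_{in}\|_{H^{12}}\lesssim\epsilon$.

\underline{Step 1 (norms independent of $\nu$):}
Define $\cF^n_*$ and $\cB^n_*$ like $\cF^n$ and $\cB^n$, but with $Z_k$ replaced by $L^2$ and $\rho$ by $1$. By \eqref{eq:sup} and $\kappa^{-1}\le\rho\le2$, we have uniformly in $\nu\in[0,1]$
\begin{align*}
\cF^{n+1}\subset\cF^n_*\subset\cF^n,\qquad\cB^{n+1}\subset\cB^n_*\subset\cB^n.
\end{align*}
Lemma \ref{lem:product} holds for these spaces with the same proof. Integration in $z$ and multiplication by $z$ are bounded on them, and $\p_x$ lowers $n$ by one.

\underline{Step 2 (regularity of the hydrostatic solution):}
We apply Theorem \ref{thm:fixed} with $\nu=0$ and $n=6$. For small $\delta$ its fixed point $F^0$ lies in the ball for $n=1$, so it gives the solution $(\phi^0,G^0)$ constructed above. With norms $O(\epsilon)$,
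\begin{align*}
\p_z^3\phi^0,\ G^0,\ F^0\in\cF^5_*,\qquad\p_z^2\phi^0\in\cB^5_*.
\end{align*}
By the boundary conditions, the lower vertical derivatives of $\phi^0$ are obtained from these by integration in $z$. Hence all $(x,z)$-derivatives of $\phi^0$ of order at most three lie in $\cF^2_*$, and those of order two lie in $\cB^3_*$. The first component of \eqref{eq:lin} gives $\dt u^0\in\cF^4_*$, and so $\dt v^0\in\cF^3_*$. All these norms are $O(\epsilon)$.

\underline{Step 3 (the residual):}
Let $\nu>0$. We form $w=(u^0,\nu v^0)$ and $f$, $K$, $M$, $\cL$ from $\phi^0$. Since $(\phi^0,G^0)$ solves \eqref{eq:nonlin} for $\nu=0$, and $G^0_2=0$,
\begin{gather*}
(\dt+z\p_x)w+v^0e_1+KG^0-M\cL w=\big(-\nu^2fD_x^2u^0,\ \nu r\big),\\
r=(\dt+z\p_x)v^0+\p_xu^0\,(G^0_1-\cL u^0)-\cL v^0.
\end{gather*}
By Step 2 and the product estimate, $r$ and $fD_x^2u^0$ are $O(\epsilon)$ in $\cF^2_*$. We remove the term $\nu r$ with the curl-free field
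\begin{align*}
G^c=-(\nu^2Q,\ \nu fr),\qquad Q=\p_x\int_0^zfr,\qquad\|Q\|_{\cF^1_*}\lesssim\epsilon.
\end{align*}
With $G^0+G^c$ in place of $G^0$, the residual becomes
\begin{align*}
\mathcal R=-\nu^2\Big(f\big(D_x^2u^0+Q+r\p_xu^0\big),\ \ \nu\,\p_xu^0\big(Q+r\p_xu^0\big)\Big),\qquad\|\mathcal R\|_{\cF^1}\lesssim\nu^2\epsilon.
\end{align*}

\underline{Step 4 (conclusion):}
The pair $(\phi^0,G^0+G^c)$ solves the linear problem \eqref{eq:lin} with parameter $\nu$, initial data $\phi_{in}$ and force
\begin{align*}
F^a=N_\nu(\phi^0,G^0+G^c)+\mathcal R.
\end{align*}
By the preceding steps $\|F^a\|_{\cF^1}\lesssim\epsilon$, so $F^a$ lies in the ball of radius $R_1$ if $\delta$ is small. By uniqueness for \eqref{eq:lin} we have $F^a=\mathcal K_\nu(F^a)+\mathcal R$. Theorem \ref{thm:fixed} then gives $\|F^\nu-F^a\|_{\cF^1}\le2\|\mathcal R\|_{\cF^1}$. Applying Theorem \ref{thm:ivp} to the difference, we find in the variables $(x,z)$ that
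\begin{align*}
\|(u^\nu-u^0,v^\nu-v^0)(t)\|_{H^2\cap W^{1,\infty}}\lesssim\nu^2\epsilon e^{-\gamma t}.
\end{align*}

Finally, fix $(t,x,y)$ and let $z^\nu$ and $z^0$ be the corresponding solutions of \eqref{eq:crocco}. Then $z^\nu-z^0=u^\nu(z^\nu)-u^0(z^0)$, and $|\p_zu^0|\le\frac12$ implies $|z^\nu-z^0|\le2|(u^\nu-u^0)(z^\nu)|$. Since $\p_zv^0$ is bounded,
\begin{align*}
|(u^\nu,v^\nu)(z^\nu)-(u^0,v^0)(z^0)|\lesssim|(u^\nu-u^0,v^\nu-v^0)(z^\nu)|.
\end{align*}
The map $y\mapsto z^\nu$ is uniformly bi-Lipschitz, so the claimed estimate in $L^2\cap L^\infty$ follows.
\end{proof}

\end{document}
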